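\documentclass[12pt,a4paper]{amsart}

\usepackage[parfill]{parskip}
\usepackage[utf8]{inputenc}
\usepackage{amsfonts,amssymb,amsmath}
\usepackage{enumerate}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}{Remark}
\newenvironment{remark}{\begin{rem}}{\hfill$\triangle$\end{rem}}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\renewcommand{\P}{\mathsf{P}}
\newcommand{\E}{\mathsf{E}}
\newcommand{\HH}{\mathsf{H}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\tr}{tr}


\begin{document}
\title[The area law for critical quantum Ising models]
{The entanglement area law for critical quantum Ising models}
\author{Claude}
\date{Autonomous unpublished manuscript}

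\begin{abstract}\noindent
The entanglement area law is expected to survive at the critical point of the
quantum Ising model in more than one dimension, although the spectral gap closes
there. We prove this for the nearest-neighbour model on $\ZZ^d$, $d\ge3$, and for
the model on $\ZZ^2$ with interactions $|x|^{-\alpha}$, $7/2<\alpha<4$. The bound
holds for sets of any shape, uniformly in the volume and in the field $h\ge h_c$.
For the nearest-neighbour model on $\ZZ^2$ we lose a logarithm. The proof cuts
the random cluster representation in two, and uses a square summability condition
on the two-point function in place of a gap.
\end{abstract}

\maketitle

\section{Introduction}\noindent
Bombelli \emph{et al.}~\cite{BKLS} and Srednicki~\cite{Sre} found that the
entanglement entropy of a region in the vacuum of a free field grows like the
boundary of the region. Hastings~\cite{Has} proved such an \emph{area law} for
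gapped spin chains, and a proof for gapped systems in the plane was recently
announced in~\cite{OAI}.

Without a gap the area law can fail, as it does for critical chains~\cite{CC} and
for Fermi seas~\cite{Wolf}. It is nevertheless expected to hold at ordinary
quantum critical points in dimensions $d\ge2$; see~\cite{ECP} for a survey. Proofs
exist for free bosons~\cite{CEP} and for states with an exact tensor network
form~\cite{VWPC}, and there are bounds under thermodynamic
hypotheses~\cite{Mas,GA}. In this paper we treat the standard example of an
interacting quantum critical point, that of the Ising model in a transverse field.

Let $d\ge2$, let $\Lambda\subset\ZZ^d$ be finite, and let $X_x,Z_x$ be the Pauli
matrices at the site $x$. For $h>0$ the Hamiltonian
\[
 H_\Lambda=-\sum_{\{x,y\}\subset\Lambda}J(x-y)\,Z_xZ_y-h\sum_{x\in\Lambda}X_x
\]
on $\bigotimes_{x\in\Lambda}\CC^2$ has a unique ground state $\psi_\Lambda$, with
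energy $E_\Lambda$. Throughout, $J$ is one of the following:
\begin{itemize}
\item the \emph{nearest-neighbour model}, $J(x)=\one_{|x|=1}$;
\item a \emph{planar Dyson model}, where $d=2$ and
$J(x)=|x|^{-\alpha}+\lambda\one_{|x|=1}$ for $x\ne0$, with $7/2<\alpha<4$ and
$\lambda\ge0$.
\end{itemize}
Here $|\cdot|$ is the Euclidean norm. For a finite set $A\subset\ZZ^d$, let $\rho$
be the reduced density matrix of $\psi_\Lambda$ on $A\cap\Lambda$. The
\emph{entanglement entropy} of $A$ is $S_\Lambda(A)=-\tr\rho\log\rho$. We write
$\partial A$ for the set of nearest-neighbour edges of $\ZZ^d$ with exactly one
endpoint in $A$.

Our starting point is a general inequality, which bounds an entanglement entropy
by a classical mutual information $I(\,\cdot\,;\cdot\,)$.

\begin{theorem}\label{thm:info}
Let $M,N$ be finite matrices with nonnegative entries such that
$\psi(a,b)=\sum_wM(a,w)N(b,w)$ satisfies $\sum_{a,b}\psi(a,b)^2=1$. Let
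$(a,b,w,w')$ be random with distribution
\begin{equation}\label{eq:cycle}
 \P(a,b,w,w')=M(a,w)\,N(b,w)\,M(a,w')\,N(b,w').
\end{equation}
Then the density matrix $\rho=\psi\psi^T$ satisfies
\[
 -\tr\rho\log\rho\le I(a,b\,;\,w,w').
\]
\end{theorem}

To produce such a factorisation of $\psi_\Lambda$ we borrow an idea from the work
of Johansson, \"Oberg and Pollicott~\cite{JOP} on transfer operators of classical
Dyson chains. They split a Fortuin--Kasteleyn (FK) graph into two halves and the
edges between them. The density with respect to a product measure then depends
only on clusters that cross the cut at least twice. The dependence across the cut
is thus of second order, and square summable variations suffice to control it.

We make the same cut in the space-time FK representation of the ground state. In
Theorem~\ref{thm:info}, $(a,b)$ will be the spins at time zero, and $w,w'$ will
record the open edges of the cut at positive and negative times. Their mutual
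information is again of second order. To state the resulting condition, put
\[
 G(x,t)=\lim_{\Lambda\uparrow\ZZ^d}
 \big\langle Z_0\psi_\Lambda,\,e^{-|t|(H_\Lambda-E_\Lambda)}Z_x\psi_\Lambda\big\rangle .
\]
By Griffiths' inequalities the limit is increasing, and $G$ decreases with $h$. The
function $G$ bounds the variation of the conditional mean of one spin as another
spin is changed (Lemma~\ref{lem:dss}). For $j\ge0$ we define the $\ell^2$ norm of
these variations at scale $2^j$ by
\[
 \omega_j^2=\sum_{x\in\ZZ^d}\
 \sup\big\{G(x-y,t)^2:\ |y|_\infty\le2^j,\ |t|\ge2^j-1\big\}.
\]

\begin{theorem}\label{thm:main}
Suppose that
\begin{equation}\label{eq:cond}
 \Omega:=\sum_{j\ge0}2^{j(1-d/2)}\,\omega_j<\infty .
\end{equation}
Then $S_\Lambda(A)\le C|\partial A|$ for all finite $A$ and $\Lambda$, where $C$
depends only on $d$, $J$ and upper bounds for $\Omega$ and $1/h$.
\end{theorem}

\begin{remark}
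In~\cite{JOP} the crossings are controlled by exponential tails of cluster sizes,
which are lost at a critical point. We use two other known tools. One crossing is
bounded by the correlation inequality of Ding, Song and Sun~\cite{DSS}. The other
is bounded on average, by revealing spins and edges in a random order. The second
device goes back to Montanari~\cite{Mon} and is a localisation scheme in the sense
of Chen and Eldan~\cite{CE}. Bauerschmidt and Dagallier~\cite{BD} combined a
related scheme with~\cite{DSS} to prove log-Sobolev inequalities.
\end{remark}

Let $h_c\in(0,\infty)$ be the \emph{critical field}: the spontaneous magnetisation
of the ground state is positive for $h<h_c$ and zero for $h>h_c$. In the
nearest-neighbour model the susceptibility diverges as
$h\downarrow h_c$~\cite{BG}. Condition~\eqref{eq:cond} allows for this, and we can
verify it at $h_c$ from the infrared bound.

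\begin{cor}\label{cor:crit}
For the nearest-neighbour model with $d\ge3$, and for the planar Dyson models,
there is a constant $C=C(d,J)$ such that
\[
 S_\Lambda(A)\le C\,|\partial A|
\]
for all $h\ge h_c$ and all finite $A,\Lambda\subset\ZZ^d$.
\end{cor}

In the remaining case the infrared bound just fails to give~\eqref{eq:cond}, and we
fall short of the area law by a logarithm.

\begin{theorem}\label{thm:plane}
For the nearest-neighbour model with $d=2$ there is a constant $C$ such that
$S_\Lambda(A)\le C|\partial A|\log|\partial A|$ for all $h\ge h_c$ and all finite
nonempty $A,\Lambda\subset\ZZ^2$.
\end{theorem}

Since the constants do not depend on $\Lambda$, these bounds pass to every
infinite-volume limit of the states $\psi_\Lambda$.

\begin{remark}
The closest earlier result is due to Aizenman and Warzel~\cite[Theorem~1.1]{AW},
who also use~\cite{DSS}. For finite-range interactions and each $h>h_c$, they prove
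$S_\Lambda(A)\le C(h)|\partial A|\log|\partial A|$ for rectangles $A$. Grimmett,
Osborne and Scudo~\cite{GOS} had earlier used the FK representation to bound the
entropy for $d=1$ and large $h$. Area laws can also be transported along gapped
paths of Hamiltonians~\cite{VMV}. These arguments all need a finite correlation
length or a gap. We know of no earlier bound at $h_c$, for any $d\ge2$, that comes
within a power of a logarithm of the area law.
\end{remark}

\begin{remark}
For $d\ge3$ the critical scaling limit is believed to be Gaussian. For the planar
Dyson models considered here it is predicted to be non-Gaussian and, for $\alpha$
close to $4$, to be that of the three-dimensional Ising model~\cite{DB}. We use
none of these predictions.
\end{remark}

\begin{remark}
For the nearest-neighbour model with $d=2$, one expects that
$G(x,t)\le C(1+|x|+|t|)^{-1-\eta}$ at $h_c$ for some $\eta>0$. This would give
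$\omega_j\le C2^{-j\eta}$, and Theorem~\ref{thm:main} would then remove the
logarithm in Theorem~\ref{thm:plane}. We do not treat the ordered phase $h<h_c$,
where $G$ does not decay.
\end{remark}

\section{The proofs of the theorems}

\subsection{Preliminaries}

The letters $c,C$ denote positive constants that depend only on $d$ and $J$ and
may change from line to line.

\subsubsection{Information}
We write $\HH$ for Shannon entropy and use the chain rule for mutual information
freely. Since relative entropy is at most the $\chi^2$-divergence, a variable
$\xi\in\{-1,+1\}$ satisfies
\begin{equation}\label{eq:chi}
 I(\xi;W\mid Y)\le
 \E\,\frac{\big(\E[\xi\mid Y,W]-\E[\xi\mid Y]\big)^2}{\Var(\xi\mid Y)} .
\end{equation}

Subadditivity and strong subadditivity~\cite{LR} give
\[
 S_\Lambda(A\triangle A')\le S_\Lambda(A\setminus A')+S_\Lambda(A'\setminus A)
 \le S_\Lambda(A)+S_\Lambda(A').
\]
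When $d=2$, the dual edges of $\partial A$ split into edge-disjoint cycles, and $A$
is the symmetric difference of their interiors. \emph{For $d=2$ we may and will
therefore assume that $A$ is the interior of one dual cycle, of length
$L=|\partial A|$.}

\subsubsection{Ising models with frozen spins}
Consider a finite graph with parameters $p_e\in[0,1)$ on its edges, and the Ising
measure
\begin{equation}\label{eq:ising}
 \P(\sigma)\propto\prod_{e=uv}\big(1-p_e+p_e\one_{\sigma_u=\sigma_v}\big),
 \qquad g(u,v):=\E\,\sigma_u\sigma_v .
\end{equation}
To \emph{freeze} a spin is to condition on its value. We call a measure
\emph{subordinate} if it is obtained from $\P$ by lowering some of the $p_e$ and
freezing some spins. Subordinate measures satisfy the FKG inequality.

Ding, Song and Sun~\cite[Corollary~1.3]{DSS} proved the following. In a
ferromagnetic Ising model on a finite graph, with arbitrary external fields in
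$[-\infty,\infty]$, the covariance of $\sigma_u$ and $\sigma_v$ is at most its
value in zero field.

\begin{lemma}\label{lem:dss}
Under any subordinate measure the following hold.
\begin{enumerate}[(i)]
\item $0\le\Cov(\sigma_u,\sigma_v)\le g(u,v)$.
\item Freezing $\sigma_v$ changes the mean of $\sigma_u$ by at most $2g(u,v)$.
\item If $g(u,v)\le\theta\le1/2$, freezing $\sigma_v$ multiplies the probability of
each value of $\sigma_u$ by a factor in $[e^{-5\theta},e^{5\theta}]$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (i) follows from FKG, \cite{DSS} and Griffiths' inequality, and it remains true
if external fields are added. For the rest we may assume that $u\neq v$ and that
neither spin is frozen. Their joint law is then proportional to
$\exp(k\sigma_u\sigma_v+a\sigma_u+b\sigma_v)$ for some reals $k,a,b$. After adding
the fields $-a$ at $u$ and $-b$ at $v$, the covariance is $\tanh k$. Thus
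$0\le\tanh k\le g(u,v)$.

The mean of $\sigma_u$ given $\sigma_v=\pm1$ is $\tanh(a\pm k)$. These two numbers
differ by at most $2\tanh k$, which gives (ii). The two conditional probabilities
of a value of $\sigma_u$ have ratio at most $e^{4k}$, and $4k\le5\tanh k$ when
$\tanh k\le1/2$. This gives (iii).
\end{proof}

\subsection{Proof of Theorem~\ref{thm:info}}

We pass to tensor powers and keep the typical entries, as in Schumacher's coding
theorem~\cite{Sch}. Write $\|\cdot\|_1$ for the trace norm, and $\|\cdot\|_2$ and
$\langle\cdot,\cdot\rangle$ for the Hilbert--Schmidt norm and inner product. Put
$S=-\tr\rho\log\rho$ and
\[
 \xi=\E\log\frac{M(a,w)^2}{\P(a,w)},\qquad
 \zeta=\E\log\frac{N(b,w)^2}{\P(b,w)} .
\]
Fix $\eps>0$. Obtain $M_n$ from $M^{\otimes n}$ by setting to zero the entries with
\[
 M^{\otimes n}(\mathbf a,\mathbf w)^2>
 e^{n(\xi+\eps)}\,\P^{\otimes n}(\mathbf a,\mathbf w).
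\]
Define $N_n$ in the same way using $\zeta$, and let $\psi_n=M_nN_n^T$. Then
\[
 \|\psi_n\|_1\le\|M_n\|_2\|N_n\|_2\le e^{n(\xi+\zeta+2\eps)/2}.
\]
We have $0\le\psi_n\le\psi^{\otimes n}$ entrywise, so $\|\psi_n\|_2\le1$.
By~\eqref{eq:cycle}, $\langle\psi_n,\psi^{\otimes n}\rangle$ is the
$\P^{\otimes n}$-probability that the entries $(\mathbf a,\mathbf w)$ and
$(\mathbf b,\mathbf w)$ are both kept. It tends to $1$ by the law of large numbers.

Split the singular value decomposition as $\psi^{\otimes n}=\phi_n+\phi_n'$, where
$\phi_n$ contains the singular values that are at most $e^{-n(S-\eps)/2}$. The law
of large numbers for the eigenvalues of $\rho$ gives $\|\phi'_n\|_2\to0$. Hence
\[
 1-o(1)=\langle\psi_n,\phi_n\rangle\le e^{-n(S-\eps)/2}\|\psi_n\|_1
 \le e^{n(\xi+\zeta-S+3\eps)/2},
\]
and so $S\le\xi+\zeta$. Since~\eqref{eq:cycle} is symmetric in $w$ and $w'$,
\begin{align*}
 \xi+\zeta&=\HH(a,w)+\HH(b,w')-\HH(a,b,w,w')=I(a,w\,;\,b,w')\\
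 &=I(a\,;\,b,w')+I(w\,;\,b\mid a)+I(w\,;\,w'\mid a,b).
\end{align*}
The last term vanishes by~\eqref{eq:cycle}. Let $W=(w,w')$. Given $W$, the variables
$a$ and $b$ are independent, so the first term is at most $I(a;b,W)=I(a;W)$. The
second is at most $I(b;W\mid a)$. These two bounds add up to $I(a,b;W)$. \qed

\subsection{Revealing the FK edges}

We return to the measure~\eqref{eq:ising}. For an edge $e=uv$ and $\tau=\pm1$ let
\[
 B_e^\tau=\{\sigma_u=\sigma_v=\tau\},\qquad
 \sigma_e=\tfrac12(\sigma_u+\sigma_v)=\one_{B_e^+}-\one_{B_e^-}.
\]
Given $\sigma$, the edges receive independent \emph{marks}: $W_e=\sigma_e$ with
probability $p_e$, and $W_e=0$ otherwise. The edges with nonzero marks are the open
edges of the usual FK coupling. The \emph{mass} of a set $F$ of edges is
$\mu(F)=\sum_{e\in F}p_e$.

Fix a set $K$ of edges and let $W=(W_e)_{e\in K}$. Give each edge an independent
clock, uniform on $[0,1]$. Let $W^s_e=W_e$ if the clock of $e$ is at most $s$, and
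$W_e^s=0$ otherwise. Thus $W^s=(W^s_e)_{e\in K}$ interpolates between $W^0=0$ and
$W^1=W$.

Conditioning on $W_e^s=\tau\ne0$ freezes both endpoints of $e$. Conditioning on
$W_e^s=0$ changes the weight of $e$ to $1-p_e+(1-s)p_e\one_{\sigma_u=\sigma_v}$.
\emph{The law of $\sigma$ given $W^s$ is therefore subordinate.}

For $F\subset K$ put
\[
 c_e(s)=\frac{p_e}{1-sp_e},\qquad \Sigma_F^s=\sum_{e\in F}c_e(s)\,\sigma_e .
\]
Given $\sigma$, the variables $W_e^s$ are independent, with mean $sp_e\sigma_e$ and
variance at most $sp_e(1-sp_e)$. So $\sum_{e\in F}W_e^s/(s(1-sp_e))$ estimates
$\Sigma_F^s$ with mean square error at most $\sum_{e\in F}p_e/(s(1-sp_e))$. The
conditional mean is the best estimator, and hence
\begin{equation}\label{eq:varF}
 \E\Var(\Sigma_F^s\mid W^s)\le\frac{\mu(F)}{s(1-s)} .
\end{equation}
Further conditioning only decreases the left hand side.

\begin{lemma}\label{lem:reveal}
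Let $\xi$ be a random vector and $Y$ a random variable, both with finitely many
values. Suppose that, given $\sigma$, the pair $(\xi,Y)$ is independent of the marks
and clocks of $K$. Write $\P_s,\E_s$ for conditioning on $(Y,W^s)$, and put
$q_s=\E_s\xi$ and $q_s^{e,\tau}=\E_s[\xi\mid B_e^\tau]$. Let $\Phi$ be smooth near
all values of these conditional means, and let
$D(q',q)=\Phi(q')-\Phi(q)-\nabla\Phi(q)\cdot(q'-q)$. Then
\[
 \E\Phi(q_1)-\E\Phi(q_0)=\int_0^1\sum_{e\in K}c_e(s)\sum_{\tau=\pm1}
 \E\big[\P_s(B_e^\tau)\,D(q_s^{e,\tau},q_s)\big]\,ds .
\]
\end{lemma}
\begin{proof}
Since $W^s$ is an independent thinning of $W^{s+\eps}$, the process $q_s$ is a
martingale. Thus $\E\Phi(q_{s+\eps})-\E\Phi(q_s)=\E D(q_{s+\eps},q_s)$.

Given $\sigma$ and $W_e^s=0$, the mark $\tau$ appears on $e$ during $(s,s+\eps]$
with probability $\eps c_e(s)\one_{B_e^\tau}$. So, with $\P_s$-probability
$\eps c_e(s)\P_s(B_e^\tau)+O(\eps^2)$, this is the only new mark, and then
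$q_{s+\eps}=q_s^{e,\tau}+O(\eps)$ by Bayes' rule. If no mark appears then
$q_{s+\eps}=q_s+O(\eps)$, which contributes $O(\eps^2)$. Several marks appear with
probability $O(\eps^2)$. Edges with $W_e^s\ne0$ contribute nothing to the stated sum,
because $\P_s(B_e^\tau)\in\{0,1\}$ for them. This identifies the derivative of
$\E\Phi(q_s)$, a function that is continuous on $[0,1]$ and smooth on $(0,1)$.
\end{proof}

\subsection{Proof that Theorem~\ref{thm:info} implies Theorem~\ref{thm:main}}

\subsubsection{The space-time graph}
Fix $\Lambda$, $A$ and $h$, and let $1/\delta$ and $\beta$ be large integers. Our
graph has vertices $(x,t)$ with $x\in\Lambda$ and
$t\in\delta\ZZ\cap[-\beta,\beta]$, and two kinds of edges:
\begin{itemize}
\item \emph{vertical} edges from $(x,t)$ to $(x,t+\delta)$, with
$p_e=1-\tanh(\delta h)$;
\item \emph{horizontal} edges from $(x,t)$ to $(y,t)$ for $t\neq0$ and $J(x-y)>0$,
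with $p_e=1-e^{-2\delta J(x-y)}\le2\delta J(x-y)$.
\end{itemize}
We identify $x$ with $(x,0)$, and say that $(x,t)$ lies \emph{over} $x$.

Sum the weight~\eqref{eq:ising} of the half $t\ge0$ over the spins with $t>0$, and
normalise the result to a unit vector $\psi(\sigma_\Lambda)$. Then
\[
 \psi\propto\big(e^{\delta h\sum X_x}\,e^{\delta\sum J(x-y)Z_xZ_y}\big)^{\beta/\delta}\one .
\]
Let $\delta\to0$ and then $\beta\to\infty$. By the Lie--Trotter formula and the
Perron--Frobenius theorem, $\psi\to\psi_\Lambda$. Likewise $g$ converges to the
two-point function of $\psi_\Lambda$, uniformly on bounded time intervals. This
limit is at most $G$, and $G$ is bounded away from zero on bounded sets. For any
fixed $T$ we may therefore assume that
\begin{equation}\label{eq:gG}
 g\big((x,t),(y,t')\big)\le2G(x-y,t-t')\qquad\text{when }|t|,|t'|\le T .
\end{equation}
We take $T<\beta$ so large that all the cuts used below lie in $|t|\le T$.

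Let $\bar J=\sum_xJ(x)$. Given all spins that do not lie over $x$, those over $x$
form an Ising chain in fields of modulus at most $\delta\bar J$. By FKG, the
conditional mean of $\sigma_x$ is bounded in modulus by its value in the constant
field $\delta\bar J$. That value converges to $\bar J/\sqrt{\bar J^2+h^2}$, the
magnetisation in the ground state of $-\bar JZ-hX$. So we may also assume that
\begin{equation}\label{eq:finite}
 \Var(\sigma_x\mid\sigma_V)\ge1/\kappa\quad\text{for all }
 V\subset\Lambda\setminus\{x\},\qquad \kappa:=2(1+\bar J^2/h^2).
\end{equation}
By continuity of the entropy, it suffices to bound the entanglement entropy $S$ of
$A\cap\Lambda$ in the state $\psi$.

\subsubsection{The cut and the factorisation}
Let $\Delta$ be a set of vertices, symmetric under $t\mapsto-t$, whose time-zero
part is $A\cap\Lambda$. The \emph{cut} $K$ is the set of edges with exactly one
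endpoint in $\Delta$. For $e=uv\in K$ we expand
\begin{equation}\label{eq:split}
 1-p_e+p_e\one_{\sigma_u=\sigma_v}
 =(1-p_e)+p_e\one_{\sigma_u=1}\one_{\sigma_v=1}
 +p_e\one_{\sigma_u=-1}\one_{\sigma_v=-1}.
\end{equation}
The three terms correspond to the three values of the mark $W_e$. Each is a
function of $\sigma_u$ times a function of $\sigma_v$.

Let $a=\sigma_{A\cap\Lambda}$ and $b=\sigma_{\Lambda\setminus A}$. Let $w$ and $w'$
be the marks of $K$ in the halves $t\ge0$ and $t\le0$. For fixed $w$, the sums over
the spins with $t>0$ inside and outside $\Delta$ separate. This gives
$\psi(a,b)=\sum_wM(a,w)N(b,w)$ with $M,N\ge0$. By the symmetry in time,
\eqref{eq:cycle} is the law of $(a,b,w,w')$ in the FK coupling.
Theorem~\ref{thm:info} now yields
\begin{equation}\label{eq:SI}
 S\le I(\sigma_\Lambda;W).
\end{equation}

\subsubsection{The information carried by the cut}
The next lemma is the second order estimate. In it, $\|\cdot\|$ is the norm of
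$\ell^2(U)$.

\begin{lemma}\label{lem:key}
Let $U\subset\Lambda$. Suppose that finitely many functions $f_i\ge0$ on $U$ and
sets $F_i\subset K$ satisfy
\begin{equation}\label{eq:cover}
 g(x,u)+g(x,v)\le\sum_if_i(x)\one_{e\in F_i}
 \qquad\text{for all }x\in U,\ e=uv\in K .
\end{equation}
Then, with $m_i=\sqrt{\mu(F_i)}$,
\[
 I(\sigma_U;W\mid\sigma_{\Lambda\setminus U})\le2\pi^2\kappa\sum_i\|f_i\|\,m_i .
\]
For any $i$ such that $p_e\le1/2$ on $F_i$, we may take instead
$m_i=\mu(F_i)\max_u\|g(\cdot,u)\|$, where $u$ runs over the endpoints of $F_i$.
\end{lemma}
\begin{proof}
Give the sites of $U$ independent uniform clocks. Let $Y_r$ consist of
$\sigma_{\Lambda\setminus U}$, the set $U_r$ of sites with clock at most $r$, and the
spins on $U_r$. We apply the chain rule in the order of the clocks, and then
\eqref{eq:chi} and~\eqref{eq:finite}. This gives
\begin{equation}\label{eq:chain}
 I(\sigma_U;W\mid\sigma_{\Lambda\setminus U})\le\kappa\int_0^1\sum_{x\in U}
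 \E\big(\E[\sigma_x\mid Y_r,W]-\E[\sigma_x\mid Y_r]\big)^2\,\frac{dr}{1-r}.
\end{equation}
The factor $1/(1-r)$ conditions on $x\notin U_r$; when $x\in U_r$ the square
vanishes.

Now use Lemma~\ref{lem:reveal} with $\xi=\sigma_x$, $Y=Y_r$ and $\Phi(q)=q^2$. The
law of $\sigma$ given $(Y_r,W^s)$ is subordinate, and we denote its covariance by
$\Cov_{r,s}$. Two applications of Lemma~\ref{lem:dss}(ii) give
\[
 |q_s^{e,\tau}-q_s|\le2\big(g(x,u)+g(x,v)\big).
\]
Since $B_e^+$ is increasing and $B_e^-$ is decreasing, FKG gives
\[
 \sum_\tau\P_s(B_e^\tau)\,|q_s^{e,\tau}-q_s|
 =\sum_\tau\big|\Cov_{r,s}(\sigma_x,\one_{B_e^\tau})\big|
 =\Cov_{r,s}(\sigma_x,\sigma_e).
\]
Hence the expectation in~\eqref{eq:chain} is at most
\[
 2\int_0^1\sum_{e=uv\in K}c_e(s)\big(g(x,u)+g(x,v)\big)\,
 \E\Cov_{r,s}(\sigma_x,\sigma_e)\,ds .
\]
The covariances are nonnegative, so we may insert~\eqref{eq:cover}. With
$\sigma(f)=\sum_{x\in U}f(x)\sigma_x$, we obtain
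\begin{equation}\label{eq:double}
 I(\sigma_U;W\mid\sigma_{\Lambda\setminus U})\le2\kappa\sum_i\int_0^1\!\!\int_0^1
 \E\Cov_{r,s}\big(\sigma(f_i),\Sigma_{F_i}^s\big)\,\frac{ds\,dr}{1-r}.
\end{equation}

The estimator $r^{-1}\sum_{x\in U_r}f(x)\sigma_x$ shows that
$\E\Var(\sigma(f)\mid Y_r)\le\|f\|^2(1-r)/r$. By this, \eqref{eq:varF} and the
Cauchy--Schwarz inequality, the $i$th integral in~\eqref{eq:double} is at most
\[
 \|f_i\|\sqrt{\mu(F_i)}\int_0^1\!\!\int_0^1\frac{ds\,dr}{\sqrt{r(1-r)s(1-s)}}
 =\pi^2\|f_i\|\sqrt{\mu(F_i)} .
\]
For the last claim, note that $\Cov_{r,s}(\sigma_x,\sigma_e)=0$ when $x\in U_r$. So
Lemma~\ref{lem:dss}(i) gives
$\E\Cov_{r,s}(\sigma_x,\sigma_e)\le\frac12(1-r)(g(x,u)+g(x,v))$. As
$c_e(s)\le2p_e$, the $i$th integral is at most
$2\|f_i\|\mu(F_i)\max_u\|g(\cdot,u)\|$.
\end{proof}

\subsubsection{The choice of the cut}
Because of the square root in Lemma~\ref{lem:key}, we want the cut at time $t$ to be
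concentrated on few cubes of side about $|t|$. We achieve this by smoothing $A$ as
time increases.

The cubes of \emph{level} $j$ are the sets $2^jz+\{0,\dots,2^j-1\}^d$, $z\in\ZZ^d$.
Two of them are at \emph{distance} $|z-z'|_\infty$, and $3Q$ is the union of the
cubes at distance at most one from $Q$. Colour a cube black if more than half of its
sites are in $A$, and white otherwise. Let $A_j$ be the union of the black cubes of
level $j$. Then $A_0=A$, and $A_j=\emptyset$ once $2^{jd}\ge2|A|$. We take
\[
 \Delta=\bigcup_{j\ge0}\big\{(x,t):\ x\in A_j\cap\Lambda,\ \
 2^j-1\le|t|<2^{j+1}-1\big\}.
\]
Let $K_j$ be the set of edges of $K$ for which the smaller value of $|t|$ at the two
endpoints lies in $[2^j-1,2^{j+1}-1)$. For a cube $Q$ of level $j$, let $F_Q$ be the
set of edges in $K_j$ with an endpoint over $Q$. Call $Q$ a \emph{boundary cube} if
$3Q$ contains level $j$ cubes of both colours.

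\begin{lemma}\label{lem:geom}
The following hold for each level $j$.
\begin{enumerate}[(i)]
\item If $Q$ is a boundary cube, then $3Q$ contains at least $c2^{j(d-1)}$ edges of
$\partial A$. Hence there are at most $C2^{-j(d-1)}|\partial A|$ boundary cubes.
\item $\mu(F_Q)\le C2^{jd}$ for every $Q$.
\item If $Q$ is not a boundary cube, then $F_Q$ has no vertical edges. In the
nearest-neighbour model it is then empty.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) Both $3Q\cap A$ and $3Q\setminus A$ have at least $2^{jd}/2$ sites. Join each
site of the first set to each site of the second by the path that adjusts the
coordinates in order. Each path contains an edge of $\partial A$, and each edge lies
on at most $C2^{j(d+1)}$ paths. This proves the first claim. The second follows
because an edge lies in at most $3^d$ of the sets $3Q$.

(ii) There are at most $2\cdot2^{jd}$ vertical edges in $F_Q$. A horizontal edge of
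$F_Q$ joins $Q$ to another cube, so these edges have mass at most
\[
 \frac{2^{j+1}}{\delta}\sum_{y\in Q,\,z\notin Q}2\delta J(y-z)
 \le4\cdot2^{jd}\sum_z|z|_1J(z)\le C2^{jd}.
\]

(iii) The vertical edges of $K_j$ lie over $A_j\triangle A_{j+1}$. If $Q$ is not a
boundary cube, then all $2^d$ children of its parent cube have the colour of $Q$.
The parent then has this colour too, so $Q$ does not meet $A_j\triangle A_{j+1}$. In
the nearest-neighbour model, a horizontal edge of $K_j$ joins adjacent cubes of
different colours, and both are boundary cubes.
\end{proof}

\subsubsection{The end of the proof of Theorem~\ref{thm:main}}
Apply Lemma~\ref{lem:key} with $U=\Lambda$, the nonempty sets $F_Q$ of all levels,
and
\[
 f_Q(x)=4\sup\{G(x-y,t):\ y\in Q,\ |t|\ge2^j-1\}\qquad(Q\text{ of level }j).
\]
Condition~\eqref{eq:cover} follows from~\eqref{eq:gG}, and $\|f_Q\|\le4\omega_j$. By
Lemma~\ref{lem:geom}, the boundary cubes contribute at most
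\[
 C\kappa\sum_j2^{-j(d-1)}|\partial A|\cdot\omega_j\,2^{jd/2}
 =C\kappa\,\Omega\,|\partial A| .
\]
In view of~\eqref{eq:SI}, this proves the theorem for the nearest-neighbour model.

In a planar Dyson model the other cubes contribute as well. Here $A$ is the interior
of a cycle of length $L$, so only levels with $\ell:=2^{-j}L\ge1$ occur. Fix such a
level with $A_j\neq\emptyset$. For a cube $Q$ that is not a boundary cube, let
$n(Q)\ge2$ be its distance from the nearest cube of the other colour. The black cubes
meet $A$, so they fit in a square of $C\ell\times C\ell$ cubes. In particular
$n(Q)\le C\ell$ if $Q$ is black. Summing the interaction over the cubes of the other
colour, we find that
\[
 \mu(F_Q)\le C\,2^{j(5-\alpha)}\,n^{-\alpha}\min(n,\ell)^2
 \qquad\text{if }n\le n(Q)<2n .
\]
Such a cube is within distance $2n$ of a boundary cube. By Lemma~\ref{lem:geom}(i) it
is within Euclidean distance $Cn2^j$ of the cycle, so there are at most
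$Cn\max(n,\ell)$ such cubes. Since
$n\max(n,\ell)\min(n,\ell)^{4/3}\le\ell n^{7/3}$ and $\alpha>7/2$, a sum over dyadic
$n$ gives
\[
 \sum_Q\mu(F_Q)^{2/3}\le C\,2^{2j(5-\alpha)/3}\,\ell\sum_nn^{(7-2\alpha)/3}
 \le CL\,2^{j(7-2\alpha)/3}.
\]
By Lemma~\ref{lem:geom}(iii), both choices of $m_i$ in Lemma~\ref{lem:key} are
available for these cubes when $\delta$ is small. With $z=\omega_j^2\mu(F_Q)$, the
cube $Q$ thus contributes at most $C\kappa\min(\sqrt z,z)\le C\kappa z^{2/3}$. As
$\omega_j\le\Omega$ when $d=2$, the total over all levels is at most
$C\kappa\,\Omega^{4/3}L$. \qed

\subsection{Proof of Corollary~\ref{cor:crit}}

By the spectral theorem and the Cauchy--Schwarz inequality, $G(0,t)$ decreases in
$|t|$ and $G(x,t)\le G(0,t)$. In particular,
\begin{equation}\label{eq:dyadic}
 \sum_{2^j\le T}2^jG(0,2^j-1)\le1+2\int_0^TG(0,t)\,dt .
\end{equation}
Put $\gamma=2$ for the nearest-neighbour model and $\gamma=\alpha-2$ for the planar
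Dyson models. Then $\epsilon(k):=\sum_xJ(x)(1-\cos k\cdot x)\ge c|k|^\gamma$ on
$[-\pi,\pi]^d$. The following consequences of reflection positivity are standard, and
we include their derivation.

\begin{lemma}\label{lem:ir}
For all $h\ge h_c$, all $x,t$ and all $T>0$,
\begin{align}
 G(x,t)&\le C(1+|x|)^{\gamma/2-d},\label{eq:space}\\
 \int_0^TG(0,t)\,dt&\le C\int_{[-\pi,\pi]^d}
 \min\big(|k|^{-\gamma},\,T|k|^{-\gamma/2}\big)\,dk .\label{eq:time}
\end{align}
\end{lemma}
\begin{proof}
The function $G$ decreases with $h$ and is a supremum of continuous functions of $h$.
So it is enough to prove the bounds uniformly for $h_c<h<h_c+1$.

Let $G_R$ be the ground state two-point function on the torus of even side $R$, with
periodised interaction. By Griffiths' inequality, $G\le\liminf_RG_R$. The spatial
Fourier transform has a spectral representation
$\hat G_R(k,t)=\int e^{-\xi|t|}\,\nu_k(d\xi)$, with $\nu_k$ a positive measure.

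The interaction is reflection positive~\cite{FILS}; in the Dyson case,
$|x|^{-\alpha}$ is a positive mixture of massive free covariances. The infrared bound
(\cite{DLS,FILS}; see also~\cite[Section~1]{Bjo}) therefore applies, and it states
that
\[
 \int_0^\infty\hat G_R(k,t)\,dt=\int\xi^{-1}\nu_k(d\xi)\le\frac1{2\epsilon(k)},
 \qquad k\ne0 .
\]
The double commutator of the Hamiltonian with the Fourier mode of $Z$ gives
$\int\xi\,\nu_k(d\xi)=2h\langle X_0\rangle\le2h$. By Cauchy--Schwarz,
$\hat G_R(k,t)\le\sqrt{h/\epsilon(k)}$ for $k\neq0$. Since $h>h_c$, comparison with
plus boundary conditions shows that
$R^{-d}\hat G_R(0,t)\le R^{-d}\hat G_R(0,0)\to0$. Fourier inversion and the limit
$R\to\infty$ now give~\eqref{eq:time}. They also give, for a cube $Q$ of side $n$,
\[
 \sum_{y,z\in Q}G(y-z,t)\le C\int|\hat\one_Q(k)|^2|k|^{-\gamma/2}\,dk
 \le Cn^{d+\gamma/2},
\]
where we split the integral at $|k|=1/n$. The Messager--Miracle-Sol\'e inequalities
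\cite{MMS,Heg}, applied to spatial reflections of the space-time graph, state that
$G(x,t)\le G(y,t)$ whenever $|x|_\infty\ge|y|_1$. With
$n=1+\lfloor|x|_\infty/d\rfloor$, the left hand side is thus at least $n^{2d}G(x,t)$.
This proves~\eqref{eq:space}.
\end{proof}

In the cases of Corollary~\ref{cor:crit} we have $\gamma<d$. We split the sum defining
$\omega_j$ at $|x|_\infty=2^{j+1}$, and use $G(x,t)\le G(0,t)$ inside
and~\eqref{eq:space} outside. This gives
$\omega_j^2\le C2^{jd}G(0,2^j-1)^2+C2^{j(\gamma-d)}$, and so
\[
 \Omega\le C\sum_j2^jG(0,2^j-1)+C\sum_j2^{j(1+\gamma/2-d)} .
\]
The first sum is bounded by~\eqref{eq:dyadic} and~\eqref{eq:time}, because
$|k|^{-\gamma}$ is integrable. The second converges because
$1+\gamma/2<1+d/2\le d$. Thus $\Omega$ and $1/h$ are bounded uniformly in $h\ge h_c$,
and Theorem~\ref{thm:main} applies. \qed

\subsection{Proof of Theorem~\ref{thm:plane}}

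Now $d=\gamma=2$, and Lemma~\ref{lem:ir} reads
\begin{equation}\label{eq:ir2}
 G(x,t)\le\frac C{1+|x|},\qquad\int_0^TG(0,t)\,dt\le C\log T\quad(T\ge2).
\end{equation}
The first bound is not square summable, so we screen off the distant spins by a second
cut.

\begin{lemma}\label{lem:two}
Let $K,K'$ be sets of edges with marks $W,W'$. Suppose that $g(u,u')\le\theta\le1/2$
for all endpoints $u$ of $K$ and $u'$ of $K'$. Then
$I(W;W')\le20\pi^2\theta\sqrt{\mu(K)\mu(K')}$.
\end{lemma}
\begin{proof}
The sets $K$ and $K'$ have no common endpoint, since $g(u,u)=1$. So conditioning on
one of them excludes no outcome on the other, and the logarithms below are smooth
where they are used.

First reveal $W'$, using Lemma~\ref{lem:reveal} with $\xi=(\one_{W=w})_w$ and
$\Phi(q)=\sum_wq_w\log q_w$, where $w$ runs over the support of $W$. By Bayes' rule
the result is
\[
 I(W;W')=\int_0^1\sum_{e'\in K'}c_{e'}(r)\sum_{\tau'}
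 \E\big[q_1\log q_1-q_0\log q_0\big]\,dr,
\]
where now $q_s=\P(B_{e'}^{\tau'}\mid W'^{\,r},W^s)$.

Next reveal $W$, using Lemma~\ref{lem:reveal} with $Y=W'^{\,r}$ and $\Phi(q)=q\log q$.
Values of $Y$ with $q_0=0$ contribute nothing and can be discarded. Here
$D(q',q)\le(q'-q)\log(q'/q)$. Write $q_s$ as a product of two one-spin conditional
probabilities. Four applications of Lemma~\ref{lem:dss}(iii) then give
$|\log(q_s^{e,\tau}/q_s)|\le20\theta$. By FKG,
\[
 \sum_{\tau,\tau'}\P_s(B_e^\tau)\,|q_s^{e,\tau}-q_s|
 =\Cov(\sigma_e,\sigma_{e'}\mid W'^{\,r},W^s).
\]
Therefore
\[
 I(W;W')\le20\theta\int_0^1\!\!\int_0^1
 \E\Cov\big(\Sigma_K^s,\Sigma_{K'}^r\mid W'^{\,r},W^s\big)\,ds\,dr,
\]
and the claim follows from Cauchy--Schwarz and~\eqref{eq:varF}.
\end{proof}

Recall that $A$ is the interior of a cycle of length $L$. We may assume that $0\in A$
and, since $S\le|A|\log2$, that $L$ is large. Keep the cut $K$ constructed above. Only
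levels with $2^j\le L$ occur, and Lemma~\ref{lem:geom} gives $\mu(K_j)\le CL2^j$. So
$\mu(K)\le CL^2$, and all endpoints of $K$ satisfy $|x|_\infty,|t|\le3L$. With
$U=\Lambda\cap[-5L,5L]^2$, \eqref{eq:SI} becomes
\begin{equation}\label{eq:nearfar}
 S\le I(\sigma_{\Lambda\setminus U};W)+I(\sigma_U;W\mid\sigma_{\Lambda\setminus U}).
\end{equation}

Let $K'$ be the set of edges with exactly one endpoint in the box
$|x|_\infty,|t|\le5L$. Then $\mu(K')\le CL^2$. By~\eqref{eq:split}, the inside and the
outside of this box are independent given $W'$. So the first term
in~\eqref{eq:nearfar} is at most $I(W;W')$. The endpoints of $K$ and $K'$ are at least
$L$ apart in space or in time, and $G(0,L)\le CL^{-1}\log L$ by~\eqref{eq:ir2}. Hence
Lemma~\ref{lem:two} applies with $\theta=CL^{-1}\log L$, and the first term is at most
$CL\log L$.

For the second term, let $x\in U$ and let $u=(y,t)$ be an endpoint of $K_j$. Let $i$ be
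the least integer with $i\ge j$ and $|x-y|_\infty\le2^i$, so that $2^i\le16L$. Then
$g(x,u)\le Ca_{ij}$, where
\[
 a_{jj}=G(0,2^j-1),\qquad a_{ij}=2^{-i}\quad(i>j).
\]
Moreover $x\in3Q$, where $Q$ is the cube of level $i$ that contains $y$. So
\eqref{eq:cover} holds for the following family, indexed by $j\le i$ and the cubes $Q$
of level $i$: the function is $Ca_{ij}\one_{3Q}$, and the set $F_{j,Q}$ consists of the
edges of $K_j$ with an endpoint over $Q$.

If $F_{j,Q}\ne\emptyset$, then $Q$ contains a boundary cube of level $j$, and so lies
within Euclidean distance $C2^i$ of the cycle. There are at most $CL2^{-i}$ such cubes.
By Cauchy--Schwarz,
\[
 \sum_Q\sqrt{\mu(F_{j,Q})}\le\sqrt{CL2^{-i}\,\mu(K_j)}\le CL\,2^{(j-i)/2}.
\]
Since $\kappa\le C$ for $h\ge h_c$, Lemma~\ref{lem:key} bounds the second term
in~\eqref{eq:nearfar} by
\[
 CL\sum_{2^j\le L}\ \sum_{i\ge j}a_{ij}\,2^i\,2^{(j-i)/2}
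 \le CL\sum_{2^j\le L}\big(2^jG(0,2^j-1)+1\big).
\]
By~\eqref{eq:dyadic} and~\eqref{eq:ir2}, this is at most $CL\log L$. \qed

\end{document}
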